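\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{Remark}{Remark}[section]
\newcommand{\mQ}{\mathbb{Q}}
\newcommand{\mR}{\mathbb{R}}
\newcommand{\mZ}{\mathbb{Z}}
\newcommand{\mA}{\mathbb{A}}
\newcommand{\mC}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\ct}{\operatorname{ct}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ta}{\tilde a}

\begin{document}

\title[Fourier coefficients and ring class twists]
{On the Resnikoff--Salda\~na conjecture in mean square over a quadratic field
and the first moment of ring class twists of spinor $L$-functions}
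\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix an imaginary quadratic field $E$. We prove that the Fourier coefficients of a Siegel cusp form of degree two whose indices belong to $E$ satisfy the Resnikoff--Salda\~na conjecture in mean square. We deduce the Lindel\"of hypothesis on average for the central values of the degree eight $L$-functions obtained by twisting the spinor $L$-function by the ring class characters of $E$. This family has about $X^2$ members, of conductor about $X^8$. The proof compares two Fourier expansions of the theta lift to $\mathrm{SO}(4,2)$. We also evaluate the local Bessel integral of an unramified tempered representation against every ramified character, which extends the generalized B\"ocherer formula to all ring class characters.
\end{abstract}

\maketitle

\section{Introduction}

The size of the Fourier coefficients of a Siegel cusp form of degree two is not governed by its Hecke eigenvalues alone. B\"ocherer predicted that it is governed by central values of $L$-functions. This is now a theorem of Furusawa and Morimoto \cite{FM}, who proved the refined Gross--Prasad conjecture for $(\mathrm{SO}(5),\mathrm{SO}(2))$. Their formula equates two quantities which are both hard to estimate. The strongest consequences drawn from it for the size of the coefficients, by Dickson, Pitale, Saha and Schmidt \cite{DPSS} and by Comtat, Marzec-Ballesteros and Saha \cite{CMS}, assume the generalized Riemann hypothesis.

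In this paper we fix the group $\mathrm{SO}(2)$, that is, the quadratic field. We prove unconditionally that both sides of the formula then satisfy the conjectured upper bound on average.

\subsection{Notation}
Let $E\subset\mC$ be an imaginary quadratic field with discriminant $-D_E$, ring of integers $\cO$ and quadratic character $\chi_E$. Put $\cO_f=\mZ+f\cO$. Let $\Cl_f$ be the class group of $\cO_f$ and $w_f$ its number of units. A \emph{ring class character} is a character $\Lambda$ of $\mA_E^\times/E^\times\mA^\times\mC^\times$. Its conductor $c(\Lambda)$ is the least $c$ such that $\Lambda$ is trivial on $\widehat{\cO}_c^\times$. We write $e(x)=e^{2\pi ix}$, and $\psi$ is the character of $\mA/\mQ$ with $\psi_\infty=e$.

Let
\[
F(Z)=\sum_{T>0}a(T)\,e(\tr TZ)
\]
be a Siegel cusp form of degree two and weight $k$ for $\Gamma_0(N)$. Put
\[
\ta(T)=a(T)\,(\det T)^{3/4-k/2}.
\]
Unless stated otherwise, the adelization $\varphi$ of $F$ generates an irreducible representation $\pi$ of $\mathrm{PGSp}_4(\mA)$, and one of the following holds:
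\begin{equation}\label{hyp}
\begin{aligned}
&k\ge3\text{ and $\pi$ is not CAP};\\
&k=2,\text{ and $\pi$ is tempered and not nearly equivalent to $\pi\otimes\chi_E$}.
\end{aligned}
\end{equation}
In the first case also $\pi$ is tempered \cite[Proposition~8.1]{FM}. Implied constants may depend on $F$, $E$ and $\eps$. The number $\eps>0$ is arbitrarily small and may change from line to line.

\subsection{The Resnikoff--Salda\~na conjecture}
The conjecture of Resnikoff and Salda\~na \cite{RS}, in its usual form for cusp forms which are not lifts, asserts that $\ta(T)\ll(\det T)^\eps$. Let $\mathcal T_E(X)$ be the set of $\mathrm{SL}_2(\mZ)$-classes of positive definite semi-integral matrices $T$ with
\[
4\det T=D_En^2,\qquad n\le X,\qquad (n,N)=1.
\]
This set has $\asymp X^2$ elements, out of $\asymp X^3$ classes with determinant in the same range. Our first result is the following.

\begin{theorem}\label{thm coeff}
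We have
\[
\sum_{T\in\mathcal T_E(X)}|\ta(T)|^2\ll X^{2+\eps}.
\]
\end{theorem}

\begin{corollary}\label{cor level one}
Let $F$ be an arbitrary cusp form of weight $k$ for $\mathrm{Sp}_4(\mZ)$. Then the estimate of Theorem~\ref{thm coeff} holds. Moreover, let $\delta>0$. For all but $O(X^{1-\delta+\eps})$ integers $n\in(X/2,X]$, every $T$ with $4\det T=D_En^2$ satisfies
\[
|a(T)|\le X^{\delta/2}(\det T)^{(k-1)/2}.
\]
\end{corollary}

\begin{Remark}
Parseval's formula, applied to all discriminants at once, bounds the sum in Theorem~\ref{thm coeff} by $X^3$. We know of no smaller exponent in the literature. The pointwise estimate of Kohnen \cite{Ko} was recently improved by Wang and Yi \cite{WY} to $a(T)\ll(\det T)^{k/2-5/12+\eps}$, which gives $X^{10/3+\eps}$.

For $N=1$ and under the generalized Riemann hypothesis, \cite{CMS} proves the optimal mean square bound for each discriminant, and hence $a(T)\ll(\det T)^{(k-1)/2+\eps}$. Theorem~\ref{thm coeff} gives both conclusions unconditionally for almost all discriminants belonging to any given field.
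\end{Remark}

\subsection{The first moment of ring class twists}
Let $\mathcal{AI}(\Lambda)$ denote the automorphic induction of $\Lambda$ to $\mathrm{GL}_2(\mA)$. The central values of $L(s,\pi\times\mathcal{AI}(\Lambda))$ considered below are non-negative by the formula of \cite{FM}.

\begin{theorem}\label{thm moment}
Suppose that $N=1$. More generally, suppose that $\varphi=\otimes_v\varphi_v$ and that, for each $p\mid N$, the local Bessel integral of $\varphi_p$ is non-zero for every unramified character of $E_p^\times/\mQ_p^\times$. Then
\[
\sum_{\substack{c(\Lambda)\le X\\ (c(\Lambda),N)=1}}
L\left(\tfrac12,\pi\times\mathcal{AI}(\Lambda)\right)\ll X^{2+\eps},
\]
where $\Lambda$ runs over the ring class characters of $E$.
\end{theorem}

\begin{Remark}
The sum has $\asymp X^2$ terms, so this is the bound predicted by the Lindel\"of hypothesis. The analytic conductor is $\asymp c(\Lambda)^8$. Thus the whole sum satisfies the convexity bound for a single term.

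For $E=\mQ\oplus\mQ$ the $L$-value would be $|L(\frac12,\pi\otimes\chi)|^2$ with a Dirichlet character $\chi$, and the corresponding bound follows from the classical large sieve. For a field there is in general no such factorization. Even an optimal large sieve inequality for the family, of the kind proved by Young \cite{Yo} in the split case, would give only $X^{3+\eps}$ by the Cauchy--Schwarz inequality.
\end{Remark}

\begin{Remark}
Our results fall short of what one expects in two ways. We obtain neither an asymptotic formula nor a matching lower bound. We also obtain nothing new for an individual coefficient or an individual $L$-value.
\end{Remark}

\subsection{The B\"ocherer formula for ring class characters}
To pass from coefficients to $L$-values we need a lower bound for local Bessel integrals against ramified characters. We evaluate them exactly in Proposition~\ref{prop local}, with the following consequence. Identify $\Cl_c$ with the set of classes of primitive $T$ of discriminant $-D_Ec^2$.

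\begin{theorem}\label{thm formula}
Suppose that $N=1$, and let $\Lambda$ be a ring class character of conductor $c$. Then
\[
\frac{1}{\langle F,F\rangle}\Bigl|\frac1{w_c}\sum_{T\in\Cl_c}a(T)\Lambda(T)^{-1}\Bigr|^2
=2^{2k-4}\,(D_Ec^2)^{k-1}\,
\frac{L\left(\frac12,\pi\times\mathcal{AI}(\Lambda)\right)}{L(1,\pi,\mathrm{Ad})}.
\]
The $L$-functions are complete, and $\langle F,F\rangle$ is normalized as in \cite[Theorem~1.4]{FM}.
\end{theorem}

\begin{Remark}
The case $c=1$ is \cite[Theorem~1.4]{FM}. An upper bound for the ramified local integrals is proved in \cite[Proposition~2.2]{CMS}, and their exact evaluation is posed as a problem in the introduction of that paper. Kuga and Tsuzuki \cite[Section~7]{KT} compute a ramified case at an inert prime. In \cite[Appendix~B]{FM} a factor of this kind is found indirectly, by comparison with Yoshida lifts.
\end{Remark}

\subsection{Method}
Let $\Theta$ be a theta lift of $\varphi$ to the group $\mathrm{SO}(4,2)$ attached to $E$. It is a cusp form, hence bounded. We expand its constant term along a long root subgroup in two ways.

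The first expansion is along the Heisenberg unipotent radical. By the pull-back formula of \cite{FM}, its coefficients are essentially the numbers $\ta(T)$ with $T$ belonging to $E$.

The second expansion is along the abelian unipotent radical. Its coefficients are indexed by the vectors $\xi$ of a Lorentzian lattice which are orthogonal to a fixed isotropic vector. In the relevant range, a given $\xi$ is orthogonal to only $O(X^\eps)$ times the average number of isotropic vectors. Hence Parseval's formula on $\mathrm{SO}(4,2)$ loses only $X^\eps$, whereas on $\mathrm{Sp}_4$ it loses a factor $X$.

The count fails when $\xi$ is divisible by a large integer. Such $\xi$ are controlled by the Hecke relations for $F$ and a bootstrapping argument.

\subsection{Organization of the paper}
Section~\ref{s:prelim} collects facts on lattices and Bessel periods, and states the main estimate. In Section~\ref{s:theta} we construct $\Theta$. Section~\ref{s:mean} contains the mean square estimate on $\mathrm{SO}(4,2)$. In Section~\ref{s:proof} we prove Theorem~\ref{thm coeff} and Corollary~\ref{cor level one}. In Section~\ref{s:local} we compute the local integrals and prove Theorems~\ref{thm moment} and \ref{thm formula}.

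\section{Preliminaries}\label{s:prelim}

\subsection{Lattices in $E$}
A basis $\lambda=(\lambda_1,\lambda_2)$ of a lattice $L\subset E$ is called \emph{oriented} if $\operatorname{Im}(\lambda_2/\lambda_1)>0$. The multiplier ring of $L$ is $\cO_f$ for some $f=f(L)$, and $\cO L/L$ is cyclic of order $f$. For an oriented basis, the form $|x\lambda_1+y\lambda_2|^2/\mathrm N(\cO L)$ is primitive of discriminant $-D_Ef^2$. We denote its class by $T_L$. The map $L\mapsto T_L$ is the usual identification of $\Cl_f$ with the classes of such forms.

The group $\widehat\cO^\times$ acts transitively on the lattices $L$ with given $\cO L$ and given $f(L)=f$, with stabilizer $\widehat\cO_f^\times$. The number of these lattices is $f\prod_{p\mid f}(1-\chi_E(p)/p)$, and
\begin{equation}\label{class number}
|\Cl_f|=|\Cl_1|\,\frac{w_f}{w_1}\,f\prod_{p\mid f}\Bigl(1-\frac{\chi_E(p)}p\Bigr).
\end{equation}
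If $c(\Lambda)\mid f$, we regard $\Lambda$ as a character of $\Cl_f$ by putting $\Lambda(t\cO_f)=\Lambda(t)$ for a finite idele $t$.

\begin{lemma}\label{lem tree}
Let $L'$ run over the sublattices of $L$ of index $s$, or over the lattices containing $L$ with index $s$. Then
\[
\sum_{L'}f(L')^{-1/2}\ll s^{1/2+\eps}f(L)^{-1/2}.
\]
\end{lemma}

\begin{proof}
The sum factors over primes, so let $s=p^j$. In the tree of $\mathrm{PGL}_2(\mQ_p)$, the $\cO_p$-stable lattices form a vertex, an edge or a line. The distance from $L$ to this subtree is $m=\operatorname{ord}_pf(L)$.

A geodesic of length $l$ starting at $L$ makes $i$ steps towards the subtree, then $r$ steps inside it, then $l-i-r$ steps away from it. Here $r=0$ unless $i=m$, so there are at most $l+1$ pairs $(i,r)$. Each pair gives at most $4p^{l-i-r}$ end points, at distance $m+l-2i-r$ from the subtree. Hence the sum of $p^{-\operatorname{ord}_pf(L')/2}$ over the sphere of radius $l$ is at most $4(l+1)p^{(l-m)/2}$. The lattices $L'$ in the lemma give distinct vertices at distance at most $j$ from $L$, and the claim follows.
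\end{proof}

\subsection{Bessel periods}
Let $P=M_PU_P$ be the Siegel parabolic subgroup of $\mathrm{GSp}_4$. Put $\mathbf m(g)=\operatorname{diag}(g,{}^tg^{-1})$ for $g\in\mathrm{GL}_2$, and let $\mathbf u(x)\in U_P$ correspond to the symmetric matrix $x$. Let $S$ be the matrix of the norm form in a basis $(1,\vartheta)$ of $\cO$, as in \cite[Section~8]{FM}. We embed $E^\times$ in $\mathrm{GL}_2$ by this basis, and in $M_P$ by $t\mapsto\operatorname{diag}(t,\det t\cdot{}^tt^{-1})$. The Bessel period is
\[
B_\Lambda(\phi)=\int_{\mA^\times E^\times\backslash\mA_E^\times}\int_{U_P(\mQ)\backslash U_P(\mA)}
\phi(\mathbf u(x)t)\,\psi(-\tr Sx)\Lambda(t)^{-1}\,dx\,dt.
\]
For $(\ell f,N)=1$ and $c(\Lambda)\mid f$, put
\[
\ta_\Lambda(\ell,f)=\frac1{|\Cl_f|}\sum_{L\in\Cl_f}\ta(\ell T_L)\Lambda(L)^{-1},
\quad\text{so that}\quad
\ta(\ell T_L)=\sum_{c(\Lambda)\mid f}\ta_\Lambda(\ell,f)\Lambda(L).
\]
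Let $h_{\ell,f}$ be the finite part of the rational matrix $\mathbf m(\operatorname{diag}(1,f))\operatorname{diag}(\ell,\ell,1,1)$. The classical description of Bessel periods (see \cite{Su}, \cite{KST}, \cite[Section~3]{CMS}) reads
\begin{equation}\label{period}
B_\Lambda(\pi(h_{\ell,f})\varphi)
=\kappa\,\frac{(\ell f)^{-k}}{|\Cl_f|}\sum_{L\in\Cl_f}a(\ell T_L)\Lambda(L)^{-1}
=\kappa'\,(\ell f)^{-3/2}\,\ta_\Lambda(\ell,f),
\end{equation}
where $\kappa,\kappa'>0$ are independent of $\Lambda$, $\ell$ and $f$.

From now on all ring class characters have conductor prime to $N$. Put
\[
R(\Lambda)=c(\Lambda)^{1/2}\,|\ta_\Lambda(1,c(\Lambda))|.
\]

\begin{lemma}\label{lem hecke}
If $(\ell f,N)=1$ and $c(\Lambda)\mid f$, then $\ta_\Lambda(\ell,f)\ll(\ell f)^\eps f^{-1/2}R(\Lambda)$.
\end{lemma}

\begin{proof}
Let $p\nmid N$ and $m_0=\operatorname{ord}_pc(\Lambda)$. By \cite[Proposition~2.1]{CMS}, which rests on Sugano's formula \cite{Su}, a spherical $\Lambda_p$-Bessel function $B$ of the tempered representation $\pi_p$ satisfies
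\[
B(h_{p^l,p^m})\ll(m-m_0+1)^3(l+1)^3\,p^{-2(m-m_0)-3l/2}\,|B(h_{1,p^{m_0}})|
\]
for $l\ge0$ and $m\ge m_0$, with an absolute constant. Apply this to \eqref{period}, one prime divisor of $\ell f$ at a time.
\end{proof}

Put
\[
\mathcal M(X)=\sum_{c(\Lambda)\le X}R(\Lambda)^2,\qquad
\mathcal N(X)=\sum_{c(\Lambda)\le X}\frac{R(\Lambda)^2}{c(\Lambda)}.
\]
Theorems~\ref{thm coeff} and \ref{thm moment} will be deduced from the following estimate.

\begin{proposition}\label{prop main}
We have $\mathcal M(X)\ll X^{2+\eps}$ and $\mathcal N(X)\ll X^{1+\eps}$.
\end{proposition}

\section{Pull-back of Fourier coefficients}\label{s:theta}

\subsection{The group $\mathrm{SO}(4,2)$}
Fix a fractional ideal $\fb$ of $\cO$. Let
\[
V=\mQ e_1\oplus\mQ e_2\oplus E\oplus\mQ e_2^*\oplus\mQ e_1^*,\qquad
V_1=\mQ e_2\oplus E\oplus\mQ e_2^*,
\]
with the quadratic form
\[
Q\Bigl(\sum_i x_ie_i+\alpha+\sum_i y_ie_i^*\Bigr)=x_1y_1+x_2y_2+\frac{|\alpha|^2}{\mathrm N\fb}.
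\]
Put $(v,w)=Q(v+w)-Q(v)-Q(w)$ and $H=\mathrm{SO}(V)$. For an isotropic vector $\epsilon$ and $v\perp\epsilon$, let
\[
u(\epsilon,v)\,w=w+(w,\epsilon)v-(w,v)\epsilon-Q(v)(w,\epsilon)\epsilon .
\]
For $\gamma\in\mathrm{GL}_2$, let $\iota(\gamma)\in H$ act by the matrix $\gamma$ on $\langle e_1,e_2\rangle$, dually on $\langle e_1^*,e_2^*\rangle$, and trivially on $E$. With $\mathbf n(x)=\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)$ we have $\iota(\mathbf n(x))=u(e_1,-xe_2^*)$.

Let $\Theta$ be a smooth function on $H(\mQ)\backslash H(\mA)$. For $\xi\in V_1$ and a row $\lambda=(\lambda_1,\lambda_2)\in E^2$, we define
\begin{align*}
\Theta^\xi(h)&=\int\Theta(u(e_1,v)h)\,\psi(-(v,\xi))\,dv,\\
\Theta_\lambda(h)&=\int\Theta\bigl(u(e_1,ze_2+\alpha_1)u(e_2,\alpha_2)h\bigr)\,
\psi(-(\alpha_1,\lambda_1)-(\alpha_2,\lambda_2))\,dz\,d\alpha_1\,d\alpha_2 .
\end{align*}
The integrals are over $v\in V_1(\mA)/V_1$, $z\in\mA/\mQ$ and $\alpha_i\in\mA_E/E$, with probability measures. These are the Fourier coefficients along the abelian and the Heisenberg unipotent radical, respectively.

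\subsection{The theta lift}
Let $\mathcal S_\fb$ be the set of sublattices of $\fb$ of index prime to $N$. For $L\in\mathcal S_\fb$, the class of $Q|_L$ is $\ell T_L$ with $\ell=[\fb:\cO L]$, and $[\fb:L]=\ell f(L)$. We write $\ta(L)=\ta(\ell T_L)$ and
\begin{equation}\label{def b}
b(L)=\sum_{\substack{L\subset L'\subset\fb\\([L':L],2D_E)=1}}
\frac{\chi_E([L':L])}{[L':L]^{1/2}}\,\ta(L').
\end{equation}
If $\lambda$ is an oriented basis of $L$, we also write $b(\lambda)=b(L)$. Sums of the shape \eqref{def b} occur in Pollack's lift to $\mathrm{SO}(4,4)$ \cite{Po}.

\begin{proposition}\label{prop lift}
There are a smooth function $\Theta$ on $H(\mQ)\backslash H(\mA)$ and a continuous function $\Psi\not\equiv0$ on the oriented $\mR$-bases of $\mC$ with the following properties.
\begin{enumerate}
\item $\Theta$ is right invariant under an open subgroup of $H(\mA_f)$, and $\Theta$ and all its right derivatives are bounded.
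\item If $\lambda$ is an oriented basis of $L\in\mathcal S_\fb$ and $\gamma\in\mathrm{GL}_2(\mR)^+$, then
\begin{equation}\label{coeff}
\Theta_\lambda(\iota(\gamma))=b(L)\,[\fb:L]^{-3/2}\,\Psi(\lambda\gamma).
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\omega_0$ be the Weil representation of $\mathrm{Sp}_4(\mA)$ on $\mathcal S(\mA_E^2)$ attached to $(E,Q)$. With $T_y=\frac12((y_i,y_j))$, it satisfies
\[
\omega_0(\mathbf m(g))\phi(y)=\chi_E(\det g)|\det g|\,\phi(yg),\qquad
\omega_0(\mathbf u(x))\phi(y)=\psi(\tr xT_y)\phi(y).
\]
We realize the Weil representation $\omega$ of $\mathrm{Sp}_4\times\mathrm O(V)$ in the mixed model $\mathcal S(M_{2\times4}(\mA)\times\mA_E^2)$ \cite{Ku}, in which
\[
\omega(g,\iota(\gamma))\Phi(x,\cdot)=|\det\gamma|^2\,\omega_0(g)\Phi({}^t\gamma xg,\cdot).
\]
Let $\theta^\Phi$ be the theta kernel, and put
\[
\Theta(h)=\int_{\mathrm{Sp}_4(\mQ)\backslash\mathrm{Sp}_4(\mA)}\varphi(g)\,\overline{\theta^\Phi(g,h)}\,dg .
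\]

We first prove (1), for any $\Phi$. The theta lift of $\pi|_{\mathrm{Sp}_4}$ to $\mathrm O(E)$ vanishes. Otherwise the Satake parameter of $\pi_p$ in $\mathrm{SO}_5(\mC)$ would have an eigenvalue of absolute value $p$ for almost all $p$, contrary to temperedness. By the tower property \cite{Ra}, the lift to $\mathrm O(V_1)$ is therefore cuspidal, and hence unitary.

Suppose that this lift is non-zero. By \cite{Pr}, its infinitesimal character is $(k-1,k-2)$. An irreducible unitary representation of $\mathrm{SO}(3,1)^\circ$ has infinitesimal character $(j,\nu)$ with $\nu\in i\mR$ or $j=0$, so $k=2$. Moreover, at almost all inert primes the Satake parameter of $\pi_p$ in $\mathrm{SO}_5(\mC)$ has the eigenvalue $-1$, which means that $\pi_p\simeq\pi_p\otimes\chi_{E,p}$. This contradicts \eqref{hyp}.

By the tower property again, $\Theta$ is cuspidal. Being of uniform moderate growth, it is rapidly decreasing together with its derivatives \cite[I.2]{MW}. This proves (1).

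Next put $x_0=(0_2\ 1_2)$, and let $\varphi_T$ be the $T$-th Fourier coefficient of $\varphi$ along $U_P$. For linearly independent $\lambda_1,\lambda_2$ we have
\begin{equation}\label{unfold}
\Theta_\lambda(h)=\int_{U_P(\mA)\backslash\mathrm{Sp}_4(\mA)}
\varphi_{T_\lambda}(g)\,\overline{\omega(g,h)\Phi(x_0,\lambda)}\,dg .
\end{equation}
This is the computation in the proof of \cite[Proposition~3.1]{FM}, without the integration over the torus. We recall its steps. The integral over $z$ retains the $x$ whose two rows are orthogonal. The integrals over $\alpha_1,\alpha_2$ force these rows to be independent. Such $x$ form the orbit of $x_0$, whose stabilizer is $U_P$, and at $x_0$ the same integrals select $y=\lambda$. (The opposite sign convention selects $y=-\lambda$, which only changes $\Psi$.)

We now choose $\Phi=\otimes_v\Phi_v$.
\begin{itemize}
\item For $p\nmid2ND_E$, let $\Phi_p$ be the characteristic function of $M_{2\times4}(\mZ_p)\times\fb_p^2$. It is fixed by $\mathrm{Sp}_4(\mZ_p)$.
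\item For $p\mid2ND_E$, let $\phi_p$ be the characteristic function of $\fb_p^2$, and let $K'$ be a compact open subgroup of $\mathrm{Sp}_4(\mQ_p)$ fixing $\phi_p$ and $\varphi$. The orbit of $x_0$ is locally closed, so there is a compact open set $\Omega$ meeting it exactly in $x_0K'$. Put $\Phi_p=1_\Omega\otimes\phi_p$. For $\lambda\in\fb^2$, the integration at $p$ in \eqref{unfold} then amounts to multiplication by a positive constant.
\end{itemize}
The function $\Phi_\infty$ will be chosen below.

For $g=\left(\begin{smallmatrix}*&*\\C&D\end{smallmatrix}\right)\in\mathrm{Sp}_4(\mR)$, put $W_T(g)=\det(Ci+D)^{-k}e(\tr T\,g\langle i1_2\rangle)$. By the Iwasawa decomposition, the integration at the primes $p\nmid2ND_E$ is a sum over the lattices $L'$ in \eqref{def b}. Let $s=[L':L]$, and let $\lambda g'$ be an oriented basis of $L'$. The modulus character contributes $s^{-3}$, the representation $\omega_0$ contributes $\chi_E(s)s$, and
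\[
\varphi_{T_\lambda}(g\,\mathbf m(g')_f)=a(T_{\lambda g'})\,s^k\,W_{T_\lambda}(g)
=\ta(L')\,s^{3/2}(\det T_\lambda)^{k/2-3/4}\,W_{T_\lambda}(g).
\]
Hence $\Theta_\lambda(\iota(\gamma))$ is a positive constant times $b(L)(\det T_\lambda)^{k/2-3/4}I(\lambda,\gamma)$, where
\[
I(\lambda,\gamma)=\int_{U_P(\mR)\backslash\mathrm{Sp}_4(\mR)}
W_{T_\lambda}(g)\,\overline{\omega(g,\iota(\gamma))\Phi_\infty(x_0,\lambda)}\,dg.
\]
The substitution $g\mapsto\mathbf m(\gamma)g$ gives $I(\lambda,\gamma)=(\det\gamma)^kI(\lambda\gamma,1)$. Since $4\det T_\lambda=D_E[\fb:L]^2$, we obtain \eqref{coeff} with $\Psi(\mu)$ a constant multiple of $(\det T_\mu)^{k/2}I(\mu,1)$.

Finally, fix an oriented $\mR$-basis $\mu_0$. Take $\Phi_\infty=\phi'\otimes\phi''$, where $\phi''(\mu_0)\ne0$ and $\phi'\ge0$ is a bump function with small support around $x_0$. Then $\Psi$ is continuous and $\Psi(\mu_0)\ne0$.
\end{proof}

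\section{A mean square estimate on $\mathrm{SO}(4,2)$}\label{s:mean}

Let $\mathcal L=\mZ e_2\oplus\fb\oplus\mZ e_2^*\subset V_1$. The form $Q$ is integral on $\mathcal L$ and has signature $(3,1)$, and $\mathcal L$ has index $D_E$ in its dual. For a non-zero vector or a sublattice $x$ of $\mathcal L$, let $\ct(x)$ be the largest integer $d$ such that $x$ lies in $d\mathcal L$.

\subsection{Isotropic vectors orthogonal to a given vector}
The following lemma is a lattice version of the familiar spacing estimate for the translates of a cusp of a modular curve (cf.\ \cite[Lemma~2.10]{Iw}).

\begin{lemma}\label{lem count}
Let $\xi\in\mathcal L$ with $Q(\xi)>0$, let $z\in V_1(\mR)$ with $Q(z)=-1$, and let $B>0$. The number of primitive isotropic vectors $\epsilon\in\mathcal L$ with $(\epsilon,\xi)=0$ and $|(\epsilon,z)|\le B$ is
\[
\ll Q(\xi)^\eps\Bigl(1+\frac{\ct(\xi)\,B}{Q(\xi)^{1/2}}\Bigr),
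\]
uniformly in $z$.
\end{lemma}

\begin{proof}
We may assume that $\xi$ is primitive. Put $q=Q(\xi)$, and let $\tau$ be the divisor function. We claim that the isotropic vectors of $\xi^\perp\cap\mathcal L$ can be divided into at most $\tau(q)$ classes, within each of which
\begin{equation}\label{cong}
D_E^4\,(\epsilon,\epsilon')\equiv0\pmod q.
\end{equation}

Let $p^j\,\|\,q$. Write $(\xi,\mathcal L_p)=p^\sigma\mZ_p$, so that $p^\sigma\mid D_E$, and choose $\eta\in\mathcal L_p$ with $(\xi,\eta)=p^\sigma$. If $j\le2\sigma$, there is nothing to prove at $p$.

Suppose that $j>2\sigma$. The Gram determinant $4qQ(\eta)-p^{2\sigma}$ of $\Pi=\mZ_p\xi+\mZ_p\eta$ has valuation $2\sigma$. Hence $p^{2\sigma}\mathcal L_p\subset\Pi\oplus W$, where $W=\Pi^\perp\cap\mathcal L_p$. The vectors of $\Pi$ orthogonal to $\xi$ are the multiples of $\xi'=\xi-2qp^{-\sigma}\eta$, and $Q(\xi')\equiv0\pmod{p^j}$. Writing $p^{2\sigma}\epsilon=x\xi'+w$, and similarly for $\epsilon'$, we get
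\[
Q(w)\equiv Q(w')\equiv0,\qquad p^{4\sigma}(\epsilon,\epsilon')\equiv(w,w')\pmod{p^j}.
\]
If $W$ is anisotropic, the vectors with $Q(w)\in p^j\mZ_p$ form a lattice, so $(w,w')\in p^j\mZ_p$. Otherwise $W$ is contained in a hyperbolic plane $\mZ_p^2$ with $Q(y_1,y_2)=y_1y_2$. In that case $(w,w')\in p^j\mZ_p$ whenever $w$ and $w'$ have the same value of $\min(\operatorname{ord}_py_1,j)$. So $j+1$ classes suffice at $p$, and the claim follows.

The orthogonal projection of $z$ to $\xi^\perp$ is $\rho z'$ with $Q(z')=-1$ and $\rho\ge1$. Hence the vectors to be counted satisfy $|(\epsilon,z')|\le B$. Up to sign, we may write $\epsilon=r(z'+v)$, where $0<r\le B$ and $v$ lies on the unit circle of the positive definite plane orthogonal to $\xi$ and $z'$. Then
\[
|(\epsilon,\epsilon')|=rr'\,Q(v-v').
\]
If $\epsilon\ne\pm\epsilon'$, then $v\ne v'$, so this number is non-zero. By \eqref{cong}, the points $v$ belonging to one class are thus at mutual distance $\gg q^{1/2}/B$. So each class contributes $O(1+Bq^{-1/2})$ vectors.
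\end{proof}

\subsection{The estimate}
Let $\Theta$ satisfy Proposition~\ref{prop lift}~(1). Choose an integer $M\ge1$ such that $\Theta$ is right invariant under $u(e_1,M\widehat{\mathcal L})$ and $u(e_2,M\widehat\fb)$. We write $\mathbf E_\alpha$ for the mean over $\alpha\in\mC/M\fb$. For $A,Y\ge1$ put
\[
\Xi(A,Y)=\{\xi=\lambda_1+ne_2:\ \lambda_1\in\fb,\ n\in\mZ,\ A\le Q(\lambda_1)<2A,\ \ct(\xi)\le Y\}.
\]

\begin{proposition}\label{prop mean}
Let $\gamma=\operatorname{diag}(t_1,t_2)\,\varkappa$ with $t_1,t_2>0$ and $\varkappa\in\mathrm{SO}(2)$. Then
\[
\mathbf E_\alpha\sum_{\xi\in\Xi(A,Y)}\bigl|\Theta^\xi(u(e_2,\alpha)\iota(\gamma))\bigr|^2
\ll A^\eps\,t_2^2\Bigl(1+\frac{Y}{t_2A^{1/2}}\Bigr).
\]
\end{proposition}

\begin{proof}
Let $H_1=\mathrm{SO}(V_1)(\mR)^\circ$, and let $K_1$ be the stabilizer of $z_0=e_2-e_2^*$. Write $h\in H_1$ as $u(e_2,\alpha)\,\iota(\operatorname{diag}(1,t))\,k_1$ with $k_1\in K_1$. Then the Haar measure is $t^{-3}\,d\alpha\,dt\,dk_1$, and $|(e_2,hz_0)|=1/t$.

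Let $\Gamma\subset H_1$ consist of the automorphisms of $\mathcal L$ whose finite part fixes $\Theta$. It has finite covolume. Its subgroup $\Gamma_\infty=u(e_2,M\fb)$ has finite index in the stabilizer of $e_2$, and preserves $\Xi(A,Y)$.

Apply Sobolev's inequality, on a fixed compact neighbourhood of $1$ in $H_1$, to the functions
\[
h\mapsto\Theta^\xi\bigl(\iota(\operatorname{diag}(t_1,1))\,h\,\iota(\varkappa)\bigr).
\]
This bounds the left hand side of the proposition by a finite sum of terms
\begin{equation}\label{thick}
t_2^2\int_{\substack{\Gamma_\infty\backslash H_1\\ |(e_2,hz_0)|\ll1/t_2}}\
\sum_{\xi\in\Xi(A,Y)}|\phi^\xi(h)|^2\,dh .
\end{equation}
Here $\phi^\xi(h)=\Theta_1^\xi(\iota(\operatorname{diag}(t_1,1))h)$, and $\Theta_1$ is a right derivative of $\Theta(\,\cdot\,\iota(\varkappa))$. We have $\phi^{\delta\xi}(\delta h)=\phi^\xi(h)$ for $\delta\in\Gamma$. By Parseval's formula,
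\begin{equation}\label{parseval}
\sum_{\xi\in V_1}|\phi^\xi(h)|^2\le\|\Theta_1\|_\infty^2\ll1,
\end{equation}
uniformly in $h$, $t_1$ and $\varkappa$.

We fold the integral in \eqref{thick} to $\Gamma\backslash H_1$. Then $|\phi^\xi(h)|^2$ is counted once for each $\delta\in\Gamma_\infty\backslash\Gamma$ with $\delta\xi\in\Xi(A,Y)$ and $|(\delta^{-1}e_2,hz_0)|\ll1/t_2$. For such $\delta$, the vector $\delta^{-1}e_2$ is primitive, isotropic and orthogonal to $\xi$. Also $A\le Q(\xi)<2A$ and $\ct(\xi)\le Y$. By Lemma~\ref{lem count}, there are $\ll A^\eps(1+Yt_2^{-1}A^{-1/2})$ such $\delta$. The proposition now follows from \eqref{parseval}.
\end{proof}

\section{Proof of Theorem~\ref{thm coeff}}\label{s:proof}

Throughout this section $X\ge2$, and all lattices belong to $\mathcal S_\fb$.

\subsection{Comparison with the Bessel periods}
For $(s,N)=1$, let $b_s(L)$ be the sum of $b(L')$ over the sublattices $L'\subset L$ of index $s$.

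\begin{lemma}\label{lem compare}
\begin{enumerate}
\item With $\fb$ running over representatives of $\Cl_1$, we have
\[
\mathcal M(X)\ll X^\eps\sum_\fb\sum_{[\fb:L]\le X}|b(L)|^2 .
\]
\item For $s\le X$ prime to $N$, we have
\[
\sum_{[\fb:L]\le X/s}\ct(L)\,|b_s(L)|^2\ll X^{1+\eps}\,\mathcal N(X/s).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Fix $c\le X$ prime to $N$. The pairs $(\fb,L)$ with $\cO L=\fb$ and $f(L)=c$ cover each element of $\Cl_c$ the same number of times. The lattices between $L$ and $\fb$ are the $\cO_{c'}L$ with $c'\mid c$. Hence $b(L)-\ta(L)$ is a sum of functions on $\Cl_c$ which factor through $\Cl_{c'}$ for proper divisors $c'$ of $c$. It is therefore orthogonal to the characters of conductor $c$. Bessel's inequality gives
\[
\sum_{(\fb,L)}|b(L)|^2\ge|\Cl_c|\sum_{c(\Lambda)=c}|\ta_\Lambda(1,c)|^2\gg c^{-\eps}\sum_{c(\Lambda)=c}R(\Lambda)^2 .
\]

(2) Put $\ta_\Lambda(L)=\ta_\Lambda([\fb:\cO L],f(L))\,\Lambda(L)$ if $c(\Lambda)\mid f(L)$, and $\ta_\Lambda(L)=0$ otherwise. Define $b_{s,\Lambda}$ from $\ta_\Lambda$ in the same way as $b_s$ is defined from $\ta$, so that $b_s=\sum_\Lambda b_{s,\Lambda}$. By Lemma~\ref{lem hecke} and two applications of Lemma~\ref{lem tree},
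\[
b_{s,\Lambda}(L)\ll X^\eps s^{1/2}f(L)^{-1/2}R(\Lambda)\qquad([\fb:L]\le X/s).
\]
Moreover $b_{s,\Lambda}(tL)=\Lambda(t)\,b_{s,\Lambda}(L)$ for $t\in\widehat\cO^\times$.

Consider the $\widehat\cO^\times$-orbit of lattices with $\cO L=\mathfrak a\fb$ and $f(L)=f$. On it, $b_{s,\Lambda}$ vanishes unless $c(\Lambda)\mid f$. Characters with different restrictions to $\widehat\cO^\times$ give orthogonal functions, and at most $|\Cl_1|$ characters share a restriction. So the sum of $|b_s(L)|^2$ over the orbit is
\[
\ll X^\eps s\sum_{c(\Lambda)\mid f}R(\Lambda)^2 .
\]
Summing over $f\le X/(s\,\mathrm N\mathfrak a)$ gives $X^{1+\eps}\mathcal N(X/s)/\mathrm N\mathfrak a$. Finally, $\ct(L)$ is the largest rational integer $u(\mathfrak a)$ dividing $\mathfrak a$, and $\sum_{\mathrm N\mathfrak a\le X}u(\mathfrak a)/\mathrm N\mathfrak a\ll(\log X)^2$.
\end{proof}

Let $\lambda$ be an oriented basis of a lattice $L$. Note that $\ct(\lambda_1)$ divides $[\fb:L]$. For $d\mid\ct(\lambda_1)$, put
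\[
b^{(d)}(\lambda)=\frac1d\sum_{j\bmod d}b\Bigl(\lambda_1,\ \lambda_2+\frac jd\lambda_1\Bigr).
\]
Fix a parameter $Y\ge1$, and let $\rho(d)=\sum_{d'\mid d,\ d'>Y}\mu(d/d')$. Then $\rho(d)=0$ for $d\le Y$, we have $|\rho(d)|\le\tau(d)$, and $\sum_{d\mid n}\rho(d)$ is the characteristic function of $n>Y$. We define
\[
b^\sharp(\lambda)=\sum_{d\mid\ct(\lambda_1)}\rho(d)\,b^{(d)}(\lambda),\qquad
b^\flat(\lambda)=b(\lambda)-b^\sharp(\lambda).
\]
For each $L$ we choose an oriented basis $\lambda_L$ whose first vector is a shortest non-zero vector of $L$.

\subsection{Vectors of small content}

\begin{lemma}\label{lem flat}
We have $\sum_{[\fb:L]\le X}|b^\flat(\lambda_L)|^2\ll YX^{2+\eps}$.
\end{lemma}

\begin{proof}
Let $\Theta$ and $\Psi$ be as in Proposition~\ref{prop lift}. For $0\ne\lambda_1\in\fb$ and $h\in H(\mR)$ we have
\begin{equation}\label{two expansions}
\sum_{n\in M^{-1}\mZ}\Theta^{\lambda_1+ne_2}(h)=\sum_{\lambda_2\in E}\Theta_{(\lambda_1,\lambda_2)}(h),
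\end{equation}
because both sides equal the $\lambda_1$-th Fourier coefficient of $\Theta$ along $u(e_1,\mQ e_2+E)$.

Let $d\mid\ct(\lambda_1)$ and $\gamma\in\mathrm{GL}_2(\mR)^+$. In \eqref{two expansions} we take
\[
h=\iota(\mathbf n(j/d))\,u(e_2,\alpha)\,\iota(\gamma)
\]
and average over $j$ modulo $dM$. On the left, this retains the terms with $n\in d\mZ$. On the right, the term indexed by $\lambda$ equals
\[
e\bigl((\alpha,\lambda_2+j\lambda_1/d)\bigr)\,\Theta_\lambda\bigl(\iota(\mathbf n(j/d)\gamma)\bigr).
\]
Now let $\lambda$ be an oriented basis of $L$. By \eqref{coeff}, the $\lambda_2$-th Fourier coefficient of
\[
\alpha\mapsto\sum_{n\in d\mZ}\Theta^{\lambda_1+ne_2}(u(e_2,\alpha)\iota(\gamma))
\]
is $b^{(d)}(\lambda)[\fb:L]^{-3/2}\Psi(\lambda\gamma)$. We have $\ct(\lambda_1+ne_2)=\gcd(n,\ct(\lambda_1))$. So if the sum is taken over the $n\in\mZ$ with $\ct(\lambda_1+ne_2)\le Y$, the same statement holds with $b^\flat$ in place of $b^{(d)}$.

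Replace $\gamma$ by $\mathbf n(x)\gamma$. This multiplies the $n$-th term by $e(-nx-(\alpha,\lambda_1)x)$. Bessel's inequality in $\alpha$ and Parseval's formula in $x$ then give
\begin{equation}\label{bessel}
\sum_{\lambda}\frac{|b^\flat(\lambda)|^2}{[\fb:L]^3}\int_0^1|\Psi(\lambda\mathbf n(x)\gamma)|^2\,dx
\le\mathbf E_\alpha\sum_{\xi\in\Xi(A,Y)}\bigl|\Theta^\xi(u(e_2,\alpha)\iota(\gamma))\bigr|^2 .
\end{equation}
Here $\lambda$ runs over the oriented bases of lattices $L\in\mathcal S_\fb$ with $A\le Q(\lambda_1)<2A$.

Let $\mathcal S(A,C)$ be the set of $L$ such that $C\le[\fb:L]<2C$ and the minimum of $Q$ on $L$ lies in $[A,2A)$. By Minkowski's theorem, it is empty unless $A\ll C$. On the left of \eqref{bessel} we keep only the bases $\lambda_L\mathbf n(j)$ with $L\in\mathcal S(A,C)$ and $j\in\mZ$. The value of $b^\flat$ does not depend on $j$, so the sum over $j$ extends the integral to $x\in\mR$. Take
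\[
\gamma=\operatorname{diag}(s_1A^{-1/2},\ s_2A^{1/2}C^{-1})\,\varkappa,
\]
and integrate over $\varkappa\in\mathrm{SO}(2)$ and over $s_1,s_2$ in a fixed large compact subinterval of $\mR_{>0}$.

Write $\lambda_L=(\lambda_1,\lambda_2)$ and $\lambda_2=\lambda_2^\perp+x_L\lambda_1$ with $\lambda_2^\perp\perp\lambda_1$. Then
\[
\lambda_L\mathbf n(x)\gamma=\mu_L\,\mathbf n\bigl((x+x_L)A/C\bigr)\operatorname{diag}(s_1,s_2)\,\varkappa,
\qquad
\mu_L=\bigl(A^{-1/2}\lambda_1,\ A^{1/2}C^{-1}\lambda_2^\perp\bigr).
\]
The bases $\mu_L$ lie in a fixed compact set of oriented $\mR$-bases. By the Iwasawa decomposition, and since $\Psi$ is continuous and non-zero, the integral of $|\Psi|^2$ over $x,s_1,s_2,\varkappa$ is $\gg C/A$. Proposition~\ref{prop mean} therefore gives
\[
\frac1{AC^2}\sum_{L\in\mathcal S(A,C)}|b^\flat(\lambda_L)|^2
\ll A^\eps\,\frac A{C^2}\Bigl(1+\frac{YC}A\Bigr)\ll\frac{A^\eps Y}C .
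\]
Thus the sum over $\mathcal S(A,C)$ is $\ll YA^{1+\eps}C$. It remains to add over dyadic $A\ll C\le X$.
\end{proof}

\subsection{Vectors of large content}

\begin{lemma}\label{lem sharp}
We have $\sum_{[\fb:L]\le X}|b^\sharp(\lambda_L)|^2\ll Y^{-1}X^{1+\eps}\sum_{s\le X}\mathcal N(X/s)$.
\end{lemma}

\begin{proof}
Let $\lambda=\lambda_L$, let $d\mid\ct(\lambda_1)$, and put $\nu=\lambda_1/d$. The sublattices of index $s$ in $\langle\nu,r\lambda_2\rangle$ are the $\langle s_1\nu,\ j\nu+s_2r\lambda_2\rangle$ with $s_1s_2=s$ and $j$ modulo $s_1$. By M\"obius inversion,
\begin{equation}\label{mobius}
b^{(d)}(\lambda)=\frac1d\sum_{rs=d}\mu(r)\,b_s(L_{r,s}),\qquad L_{r,s}=\langle\nu,\ r\lambda_2\rangle .
\end{equation}
The index $[\fb:L_{r,s}]$ equals $[\fb:L]/s$ and is divisible by $r$.

Given $r$, $s$ and a lattice $L'$, we claim that $L_{r,s}=L'$ for $O(rs\ct(L'))$ lattices $L$. Indeed, $\nu$ is a primitive vector of $L'$ with
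\[
Q(\nu)\ll[\fb:L]/d^2\le[\fb:L'],
\]
so there are $O(1)$ choices for $\nu$. Once $\nu$ is chosen, $r\lambda_2$ is determined modulo $\mZ\nu$. Hence $\lambda_2$ is determined modulo $\fb\cap r^{-1}\mZ\nu=u^{-1}\mZ\nu$, where $u=\gcd(r,\ct(\nu))$. Since $L=\langle d\nu,\lambda_2\rangle$, this leaves at most $du$ choices for $L$. Finally $L'\subset u\fb$, so $u\le\ct(L')$. This proves the claim.

By \eqref{mobius}, the Cauchy--Schwarz inequality and the divisor bound,
\[
\sum_{[\fb:L]\le X}|b^\sharp(\lambda_L)|^2
\ll X^\eps\sum_{\substack{s\le X\\(s,N)=1}}\ \sum_{[\fb:L']\le X/s}\ct(L')\,|b_s(L')|^2
\sum_{\substack{r\mid[\fb:L']\\ rs>Y}}\frac1{rs}.
\]
The inner sum is $\ll X^\eps/Y$. Now apply Lemma~\ref{lem compare}~(2).
\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Proposition~\ref{prop main}]
Let $\beta$ be the infimum of the numbers $\beta'\ge1$ for which $\mathcal N(X)\ll X^{\beta'}$. It is finite by Hecke's bound $a(T)\ll(\det T)^{k/2}$. Lemma~\ref{lem compare}~(1) and Lemmas~\ref{lem flat} and \ref{lem sharp} give
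\[
\mathcal M(X)\ll X^\eps\bigl(YX^2+Y^{-1}X^{1+\beta}\bigr).
\]
Taking $Y=X^{(\beta-1)/2}$, we obtain $\mathcal M(X)\ll X^{(3+\beta)/2+\eps}$. By partial summation, $\mathcal N(X)\ll X^{(1+\beta)/2+\eps}$. Hence $\beta\le(1+\beta)/2$. So $\beta=1$, and both bounds follow.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm coeff}]
The elements of $\mathcal T_E(X)$ are the classes $\ell T_L$ with $L\in\Cl_f$, $\ell f\le X$ and $(\ell f,N)=1$. By Parseval's formula on $\Cl_f$ and Lemma~\ref{lem hecke},
\[
\sum_{T\in\mathcal T_E(X)}|\ta(T)|^2
\ll X^\eps\sum_{\ell f\le X}\ \sum_{c(\Lambda)\mid f}R(\Lambda)^2
\ll X^{1+\eps}\mathcal N(X)\ll X^{2+\eps}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor level one}]
For the first assertion we may assume that $F$ is a Hecke eigenform. If it is not a Saito--Kurokawa lift, then Theorem~\ref{thm coeff} applies.

For a Saito--Kurokawa lift, the Maass relation reads
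\[
a(\ell T_L)=\sum_{d\mid\ell}d^{k-1}\,C\bigl(D_E(\ell f/d)^2\bigr),
\]
where $C(n)$ are the Fourier coefficients of an eigenform of weight $k-\frac12$. The Shimura correspondence and Deligne's bound give $C(D_En^2)\ll n^{k-3/2+\eps}$. Hence $\ta(\ell T_L)\ll\ell^{1/2}X^\eps$, and the sum is $\ll X^\eps\sum_{\ell f\le X}\ell f\ll X^{2+\eps}$.

The second assertion follows from the first by Markov's inequality.
\end{proof}

\section{Explicit formula for ring class characters}\label{s:local}

\subsection{The local Bessel integral}
Let $p\nmid N$, and let $\phi^\circ$ be a spherical unit vector in $\pi_p$. Let $\Lambda$ be a unitary character of $E_p^\times/\mQ_p^\times$. Put $\mathcal U_j=(\cO_{p^j}\otimes\mZ_p)^\times$, and suppose that $\Lambda$ is trivial on $\mathcal U_m$ but not on $\mathcal U_{m-1}$, where $m\ge1$. We give volume one to $U_P(\mZ_p)$ and to the image of $\mathcal U_0$ in $E_p^\times/\mQ_p^\times$.

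Let $\phi=\pi_p(h_{1,p^m})\phi^\circ$. Its local Bessel integral is
\[
\alpha_p(\phi)=\int_{E_p^\times/\mQ_p^\times}\int^{\mathrm{st}}_{U_P(\mQ_p)}
\langle\pi_p(\mathbf u(x)t)\phi,\phi\rangle\,\psi(-\tr Sx)\Lambda(t)^{-1}\,dx\,dt .
\]
The inner integral stabilizes and the outer one converges absolutely \cite{Liu}. The normalized integral is
\[
\alpha_p^\natural(\phi)=
\frac{L(1,\pi_p,\mathrm{Ad})\,L(1,\chi_{E,p})}{\zeta_p(2)\zeta_p(4)\,L(\frac12,\pi_p\times\mathcal{AI}(\Lambda))}\,\alpha_p(\phi).
\]

\begin{proposition}\label{prop local}
Whether $p$ is split, inert or ramified in $E$, we have
\[
\alpha_p^\natural(\phi)=p^{-4m}L(1,\chi_{E,p})^2.
\]
\end{proposition}

\begin{proof}
We express the stable integral by Jacquet integrals, as Lapid and Mao \cite{LM} do in the Whittaker case. We then evaluate these by the inversion over lattices which is standard for Siegel series (cf.\ \cite{Kit}).

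Conjugation by $h_{1,p^m}$ replaces $\phi$ by $\phi^\circ$ and produces the Jacobian $p^{-3m}$. After this, $\mZ_p^2$ is identified with $L_0=\cO_{p^m}\otimes\mZ_p$, and $S$ is replaced by the norm form $T$ on $L_0$. The form $T$ is primitive.

Write $\pi_p=\operatorname{Ind}_P\sigma$, where $\sigma$ is an unramified unitary principal series representation of $M_P$. Let $w=\left(\begin{smallmatrix}0&-1_2\\1_2&0\end{smallmatrix}\right)$ and $\sigma'(g)=\sigma(wgw^{-1})$. For a lattice $L=gL_0$, put $v_L=\sigma'(\mathbf m(g))\phi^\circ(1)$. Then
\[
\phi^\circ(w\mathbf u(x))=[L(x):L_0]^{-3/2}\,v_{L(x)},\qquad L(x)=\mZ_p^2+x\mZ_p^2 .
\]
There are $z_1,z_2$ of absolute value one such that $v_{p^{-1}L}=z_1z_2v_L$ and, for $\operatorname{Re}s$ large,
\begin{equation}\label{tamagawa}
\sum_{L'\supset L}[L':L]^{-3/2-s}v_{L'}=\prod_{i=1,2}(1-z_ip^{-1-s})^{-1}\,v_L .
\end{equation}
The adjoint Satake parameter of $\pi_p$ has the eigenvalues $1$, $1$, $z_1^{\pm1}$, $z_2^{\pm1}$, $(z_1z_2)^{\pm1}$ and $(z_1/z_2)^{\pm1}$.

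\emph{The Jacquet integral.} For $\operatorname{Re}s$ large, put
\[
J_s=\int[L(x):L_0]^{-3/2-s}\,v_{L(x)}\,\psi(-\tr Tx)\,dx .
\]
Let $L\supset L_0$. Choose a basis $y',y$ of $L_0$ with $L=\langle p^{-i}y',p^{-j}y\rangle$ and $0\le i\le j$. Since $T$ is primitive, the integral of $\psi(-\tr Tx)$ over the group $\{x:L(x)\subset L\}$ vanishes unless $i=0$ and $p^j\mid T(y)$. In that case it equals $p^j$.

Call $L$ \emph{admissible} if $[L:L_0]\,T$ is integral on $L$. For $i=0$, this is the condition $p^j\mid T(y)$. Thus \eqref{tamagawa} gives
\[
J_s=\prod_{i=1,2}(1-z_ip^{-1-s})\sum_{\substack{L\text{ admissible}\\ L/L_0\text{ cyclic}}}[L:L_0]^{-1/2-s}\,v_L .
\]
The number of terms of each index is bounded, also when $T$ varies in a small neighbourhood. So the series converges uniformly there for $\operatorname{Re}s\ge0$. It follows that the $L^2$-Fourier transform of $x\mapsto\phi^\circ(w\mathbf u(x))$ is continuous near $T$, with value $J=J_0$ at $T$.

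The admissible lattices are the $p^{-i}L$ with $i\ge0$, $L$ admissible and $L/L_0$ cyclic. Hence
\begin{equation}\label{J}
J=\Bigl(1-\frac{z_1}p\Bigr)\Bigl(1-\frac{z_2}p\Bigr)\Bigl(1-\frac{z_1z_2}p\Bigr)
\sum_{L\text{ admissible}}[L:L_0]^{-1/2}\,v_L .
\end{equation}
Modulo $p$, the form $T$ has exactly one isotropic line. So every admissible $L\ne L_0$ contains $L_1=\cO_{p^{m-1}}\otimes\mZ_p$. The group $\mathcal U_{m-1}$ fixes $L_1$ and multiplies $T$ by units. It therefore permutes the admissible lattices $L\ne L_0$, and the sum of the terms with $L\ne L_0$ in \eqref{J} is $\mathcal U_{m-1}$-invariant.

\emph{The stable integral.} The inner product on $\pi_p$ is
\[
\langle\phi_1,\phi_2\rangle=\frac{\zeta_p(4)}{\zeta_p(1)}\int\langle\phi_1(w\mathbf u(x)),\phi_2(w\mathbf u(x))\rangle\,dx,
\]
the constant being the proportion of the big cell in $(P\backslash\mathrm{GSp}_4)(\mathbb F_p)$. By Plancherel's theorem, the integral of a matrix coefficient against $\psi(-\tr Tx)$ over $U_P(p^{-j}\mZ_p)$ is this constant times the mean, over a neighbourhood of $T$, of the inner product of the two Fourier transforms. The neighbourhood shrinks to $T$ as $j\to\infty$. Hence
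\[
\alpha_p(\phi)=p^{-3m}\,\frac{\zeta_p(4)}{\zeta_p(1)}\int_{E_p^\times/\mQ_p^\times}\langle\sigma'(t)J,J\rangle\,\Lambda(t)^{-1}\,dt .
\]
This integral depends only on the $\Lambda|_{\mathcal U_{m-1}}$-isotypic component of $J$. So we may replace the sum in \eqref{J} by $v_{L_0}$.

\emph{The integral over the torus.} If $t\notin\mQ_p^\times\mathcal U_{m-1}$, then the relative position of $L_0$ and $tuL_0$ is independent of $u\in\mathcal U_{m-1}$. These cosets contribute nothing. If $t\in\mathcal U_{m-1}\smallsetminus\mathcal U_m$, then the relative position of $L_0$ and $tL_0$ is $\operatorname{diag}(p,p^{-1})$, and
\[
\langle v_{tL_0},v_{L_0}\rangle=\omega:=\frac{p(z_1/z_2+z_2/z_1)+p-1}{p(p+1)} .
\]
Since $\mathcal U_m$ has volume $p^{-m}L(1,\chi_{E,p})$, we get
\begin{align*}
\int\langle\sigma'(t)v_{L_0},v_{L_0}\rangle\Lambda(t)^{-1}\,dt
&=p^{-m}L(1,\chi_{E,p})\,(1-\omega)\\
&=p^{-m}L(1,\chi_{E,p})\,\frac{\zeta_p(2)}{\zeta_p(1)}\Bigl|1-\frac{z_1}{z_2p}\Bigr|^2 .
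\end{align*}
Collecting the factors, we obtain
\[
\alpha_p(\phi)=p^{-4m}L(1,\chi_{E,p})\,\frac{\zeta_p(2)\zeta_p(4)}{L(1,\pi_p,\mathrm{Ad})}.
\]
As $\Lambda$ is ramified, $L(s,\pi_p\times\mathcal{AI}(\Lambda))=1$, and the proposition follows.
\end{proof}

\subsection{Proof of Theorems~\ref{thm moment} and \ref{thm formula}}
By \cite[Theorem~1.2]{FM}, there is a constant $K>0$, depending only on $\pi$, $E$ and the measures, such that
\[
\frac{|B_\Lambda(\phi)|^2}{\langle\phi,\phi\rangle}
=K\,L\left(\tfrac12,\pi\times\mathcal{AI}(\Lambda)\right)
\prod_v\frac{\alpha_v^\natural(\phi_v)}{\langle\phi_v,\phi_v\rangle}
\]
for every $\Lambda$ and every non-zero decomposable $\phi\in\pi$. We take $\phi=\pi(h_{1,c})\varphi$ with $c=c(\Lambda)$.

The factor at $p\nmid cN$ is $1$. The factor at $\infty$ is a positive constant independent of $\Lambda$, because $\Lambda_\infty$ is trivial. Both facts are established in \cite{DPSS} and \cite[Section~8, Appendix~B]{FM}. By Proposition~\ref{prop local},
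\begin{equation}\label{global}
|B_\Lambda(\phi)|^2=K'\,J_N(\Lambda)\,c^{-4}\prod_{p\mid c}L(1,\chi_{E,p})^2\cdot
L\left(\tfrac12,\pi\times\mathcal{AI}(\Lambda)\right),
\end{equation}
where $K'>0$ is independent of $\Lambda$ and $J_N(\Lambda)$ is the product of the local factors at $p\mid N$.

Under the hypothesis of Theorem~\ref{thm moment}, each factor of $J_N(\Lambda)$ is a positive continuous function on the compact group of unramified unitary characters. Hence $J_N(\Lambda)\asymp1$. By \eqref{period}, the left hand side of \eqref{global} is $\kappa'^2c^{-4}R(\Lambda)^2$. Therefore
\[
L\left(\tfrac12,\pi\times\mathcal{AI}(\Lambda)\right)\ll c^\eps R(\Lambda)^2,
\]
and Theorem~\ref{thm moment} follows from Proposition~\ref{prop main}.

Now let $N=1$, and put $\mathcal B(\Lambda)=w_c^{-1}\sum_{T\in\Cl_c}a(T)\Lambda(T)^{-1}$. By \eqref{class number} and \eqref{period},
\[
B_\Lambda(\phi)=\frac{\kappa w_1}{|\Cl_1|}\,c^{-k-1}\prod_{p\mid c}L(1,\chi_{E,p})\cdot\mathcal B(\Lambda).
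\]
When this is inserted in \eqref{global}, the Euler factors cancel, and we find
\[
|\mathcal B(\Lambda)|^2=K''\,c^{2k-2}\,L\left(\tfrac12,\pi\times\mathcal{AI}(\Lambda)\right).
\]
The constant $K''$ is a product of global and archimedean factors which do not involve $\Lambda$. It is the product evaluated in the proof of \cite[Theorem~1.4]{FM}, namely
\[
K''=\frac{2^{2k-4}D_E^{k-1}\langle F,F\rangle}{L(1,\pi,\mathrm{Ad})}.
\]
This proves Theorem~\ref{thm formula}.\qed

\begin{thebibliography}{99}

\bibitem{CMS}
F. Comtat, J. Marzec-Ballesteros and A. Saha,
\emph{Bounds on Fourier coefficients and global sup-norms for Siegel cusp forms of degree 2.}
J. Lond. Math. Soc. (2) \textbf{111} (2025), e70119.

\bibitem{DPSS}
M. Dickson, A. Pitale, A. Saha and R. Schmidt,
\emph{Explicit refinements of B\"ocherer's conjecture for Siegel modular forms of squarefree level.}
J. Math. Soc. Japan \textbf{72} (2020), 251--301.

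\bibitem{FM}
M. Furusawa and K. Morimoto,
\emph{On the Gross--Prasad conjecture with its refinement for $(\mathrm{SO}(5),\mathrm{SO}(2))$ and the generalized B\"ocherer conjecture.}
arXiv:2205.09503.

\bibitem{Iw}
H. Iwaniec,
\emph{Spectral methods of automorphic forms.}
2nd ed., Grad. Stud. Math. \textbf{53}, Amer. Math. Soc., 2002.

\bibitem{Kit}
Y. Kitaoka,
\emph{Dirichlet series in the theory of Siegel modular forms.}
Nagoya Math. J. \textbf{95} (1984), 73--84.

\bibitem{Ko}
W. Kohnen,
\emph{Estimates for Fourier coefficients of Siegel cusp forms of degree two.}
Compositio Math. \textbf{87} (1993), 231--240.

\bibitem{KST}
E. Kowalski, A. Saha and J. Tsimerman,
\emph{Local spectral equidistribution for Siegel modular forms and applications.}
Compos. Math. \textbf{148} (2012), 335--384.

\bibitem{Ku}
S. Kudla,
\emph{On the local theta-correspondence.}
Invent. Math. \textbf{83} (1986), 229--255.

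\bibitem{KT}
S. Kuga and M. Tsuzuki,
\emph{The Rankin--Selberg integral on $\mathrm{GSp}(2)$ for square free levels.}
arXiv:2407.05583.

\bibitem{LM}
E. Lapid and Z. Mao,
\emph{A conjecture on Whittaker--Fourier coefficients of cusp forms.}
J. Number Theory \textbf{146} (2015), 448--505.

\bibitem{Liu}
Y. Liu,
\emph{Refined global Gan--Gross--Prasad conjecture for Bessel periods.}
J. Reine Angew. Math. \textbf{717} (2016), 133--194.

\bibitem{MW}
C. M\oe glin and J.-L. Waldspurger,
\emph{Spectral decomposition and Eisenstein series.}
Cambridge Tracts in Math. \textbf{113}, Cambridge Univ. Press, 1995.

\bibitem{Po}
A. Pollack,
\emph{A quaternionic Saito--Kurokawa lift and cusp forms on $G_2$.}
Algebra Number Theory \textbf{15} (2021), 1213--1244.

\bibitem{Pr}
T. Przebinda,
\emph{The duality correspondence of infinitesimal characters.}
Colloq. Math. \textbf{70} (1996), 93--102.

\bibitem{Ra}
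S. Rallis,
\emph{On the Howe duality conjecture.}
Compositio Math. \textbf{51} (1984), 333--399.

\bibitem{RS}
H. L. Resnikoff and R. L. Salda\~na,
\emph{Some properties of Fourier coefficients of Eisenstein series of degree two.}
J. Reine Angew. Math. \textbf{265} (1974), 90--109.

\bibitem{Su}
T. Sugano,
\emph{On holomorphic cusp forms on quaternion unitary groups of degree $2$.}
J. Fac. Sci. Univ. Tokyo Sect. IA Math. \textbf{31} (1985), 521--568.

\bibitem{WY}
H. Wang and S. Yi,
\emph{An unconditional $5/12$ saving for Fourier coefficients of Siegel cusp forms of degree two.}
arXiv:2612.27136.

\bibitem{Yo}
M. P. Young,
\emph{The large sieve for self-dual Eisenstein series of varying levels.}
arXiv:2208.03358.

\end{thebibliography}
\end{document}
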